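\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prin}[theo]{Principle}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Rel}{\mathcal R}
\newcommand{\Cpt}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Dil}{Dil}
\DeclareMathOperator{\cp}{cp}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title{Smoothing of Lipschitz Maps with General Dilation Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
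The $k$-dilation of a map is the largest factor by which it stretches $k$-dimensional volume. For $k\ge2$ a bound on it is a nonconvex constraint, which mollification does not respect. We prove that every Lipschitz map between Riemannian manifolds is nevertheless a uniform limit of smooth maps whose $k$-dilations converge to its own, for all $k$ simultaneously and in all dimensions. More generally, Lipschitz solutions can be smoothed for every open first order relation that is preserved by precomposition with linear contractions. The proof glues maps along corrugated walls and lowers the dimension by means of a Monge--Amp\`ere equation. It follows that Lipschitz maps and smooth maps have the same infimal $k$-dilation in every homotopy class. In particular, Guth's lower bound for essential maps $\Sph^m\to\Sph^{m-1}$ holds for Lipschitz maps.
\end{abstract}

\section{Introduction}\label{sect:intro}
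The $k$-dilation of a locally Lipschitz map $f:M\to N$ between Riemannian manifolds is
\[
  \Dil_k(f)=\esssup_{x\in M}\,|\Lambda^k df(x)| \;,
\]
where $|\Lambda^k df|$ is the product of the $k$ largest singular values of $df$. For $k=1$ this is the local Lipschitz constant. The maps with $\Dil_2(f)\le1$ are the area-nonincreasing maps of scalar curvature geometry \cite{Llarull,CHS}.

The problem treated here is whether a Lipschitz map can have smaller $k$-dilation, by a definite amount, than all smooth maps near it. For $k=1$ it cannot, because the constraint is convex and convolution applies (see e.g., \cite{GW}). For $k\ge2$ convolution fails already in the plane. The map
\[
  f(x_1,x_2)=\big((x_1-|x_2|)^+,\;(x_2-|x_1|)^+\big)
\]
takes its values in the coordinate axes, so $\Dil_2(f)=0$. Yet its convolution with any radial mollifier has derivative $\frac14 I$ at the origin. A general Lipschitz map may have such singularities on a dense set.

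We solve the problem for all $k$ and all dimensions. The only feature of the constraint that we use is that it survives precomposition with a linear contraction, and we call such constraints \emph{stable}. They obey two rules:

\emph{Gluing Principle}: maps that satisfy a stable constraint and are sufficiently close in the uniform norm can be patched together, with arbitrarily small loss in the constraint. Their derivatives need not be close.

\emph{Smoothing Principle}: a Lipschitz map that satisfies a stable constraint is a uniform limit of smooth maps that satisfy it with arbitrarily small loss.

The exact statements are Principle~\ref{prin:glue} and Theorem~\ref{theo:main}.

Smooth and Lipschitz maps have so far required separate arguments in this subject. Guth \cite{Guth} proves his lower bounds on $k$-dilation for $C^1$ maps, and in Section~13 of that paper he raises the matter of extending the notion to Lipschitz and weaker maps. Goldstein, Haj{\l}asz and Pankka \cite{GHP} treat essential Lipschitz maps $\Sph^m\to\Sph^{m-1}$ for $m=3,4$ by means of a generalized Hopf invariant. Cecchini, Hanke and Schick \cite{CHS} treat area-nonincreasing Lipschitz maps by index theory for Lipschitz bundles. For exact constraints the two classes really differ: Wenger and Young \cite{WY} construct Lipschitz maps of low rank that have no smooth counterparts, and rank bounds cannot in general be kept under smooth approximation \cite{GH}. We know of no earlier general smoothing theorem for $\Dil_k$ with $1<k<\dim M$.

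Several ideas in the proof have precedents. Corrugations on successively finer scales go back to Nash \cite{Nash54}. Our walls are relatives of Whitney's connected critical sets \cite{Whitney}. The stretching of thin sets by maps close to the identity is akin to the width functions of Alberti, Cs\"ornyei and Preiss \cite{ACP}, whose work also has as a theme that null sets are thin in some direction. Making a map depend on fewer variables by precomposition is the ``opening'' technique for Sobolev maps, see \cite{BPVS}.

Section~\ref{sect:rel} introduces stable constraints and their Lipschitz solutions. In Section~\ref{sect:glue} we construct the walls and derive the Gluing Principle. Section~\ref{sect:const} proves the Smoothing Principle for a constant constraint in $\R^n$, by induction on $n$. Section~\ref{sect:manifold} passes to variable constraints and to manifolds. Section~\ref{sect:dil} draws the consequences for the $k$-dilation and shows by two examples that the hypotheses are needed.

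\section{Stable Constraints on the Derivative}\label{sect:rel}
Manifolds are second countable and without boundary, and smooth means $C^\infty$. We write $B_R$ for the open ball of radius $R$ about the origin and $|A|$ for the operator norm. A \emph{contraction} is a linear map $S$ with $|S|\le1$. For a square matrix $A$, not necessarily symmetric, $A\ge c$ means that $\langle Av,v\rangle\ge c|v|^2$ for all $v$.

\subsection{Stable Sets of Matrices}
\begin{defi}[Stable Sets]
A set $K\subset\R^{q\times n}$ is stable if $AS\in K$ for all $A\in K$ and all contractions $S\in\R^{n\times n}$.
\end{defi}

Compact stable sets will always be nonempty. For such a set we put
\[
  K^r=\{A:\dist(A,K)\le r\} \;,
\]
with the distance taken in the operator norm. Then $K^r$ is compact and stable, and $(K^r)^s\subset K^{r+s}$. Moreover,
\begin{align}
  A\in K,\quad |A|\le L,\quad |S|\le1+\eps
     \qquad&\Rightarrow\qquad AS\in K^{L\eps} \;, \label{eqn:rule1}\\
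  |A|\le r \qquad&\Rightarrow\qquad A\in K^r \;. \label{eqn:rule2}
\end{align}
The first rule holds because $AS/(1+\eps)\in K$, and the second because $0\in K$.

\subsection{Stable Relations and their Solutions}
Let $M$ and $N$ be Riemannian manifolds. The jet space $J^1(M,N)$ consists of the triples $(x,y,A)$ with $A:T_xM\to T_yN$ linear. At a point of differentiability of $f$ we write $j^1f(x)=(x,f(x),df(x))$.

\begin{defi}[Stable Relations]\label{def:rel}
A set $\Rel\subset J^1(M,N)$ is a stable relation if $(x,y,A)\in\Rel$ implies $(x,y,AS)\in\Rel$ for every contraction $S$ of $T_xM$.
\begin{enumerate}[1.]
\item A smooth solution of $\Rel$ is a smooth map $g$ with $j^1g(x)\in\Rel$ for all $x$.
\item A Lipschitz solution of $\Rel$ is a locally Lipschitz map $f$ such that for every point there are a neighborhood $U$ and a compact set $\Cpt\subset\Rel$ with $j^1f(x)\in\Cpt$ for a.e.\ $x\in U$.
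\end{enumerate}
\end{defi}

In part 2 we may and do assume that $y=f(x)$ for all $(x,y,A)\in\Cpt$.

\section{Gluing along Corrugated Walls}\label{sect:glue}
Interpolating between two maps with a cutoff function violates a nonconvex constraint on the transition region of the cutoff. We will make this region so thin and so corrugated that a diffeomorphism close to the identity stretches it strongly in \emph{every} direction, while compressing very little elsewhere. Precomposition with the inverse diffeomorphism then restores the constraint.

\subsection{Almost Monotone Changes of Variables}
\begin{lem}\label{lem:diffeo}
Let $\Omega\subset\R^n$ be open. Let $T:\R^n\to\R^n$ be bounded and continuous, smooth on $\Omega$ and zero outside $\Omega$, and suppose that
\begin{equation}\label{eqn:mono}
  \langle T(x)-T(x'),x-x'\rangle\ge-\tfrac12|x-x'|^2 \qquad\text{for all } x,x'\in\R^n \;.
\end{equation}
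Then $\Phi=\id+T$ restricts to a diffeomorphism of $\Omega$. Its inverse $\psi$ satisfies $|\psi-\id|\le\sup|T|$, and for $x\in\Omega$ and $c\ge-\frac12$,
\begin{equation}\label{eqn:inv}
  DT(x)\ge c \qquad\Rightarrow\qquad |D\psi(\Phi(x))|\le\frac1{1+c} \;.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eqn:mono}, $\Phi$ is injective. For each $y$ the bounded map $x\mapsto y-T(x)$ has a fixed point by Brouwer's theorem, so $\Phi$ is surjective. Since $\Phi$ fixes every point outside $\Omega$, it maps $\Omega$ onto itself. If $DT(x)\ge c$, then $|D\Phi(x)v|\ge(1+c)|v|$ for all $v$. By \eqref{eqn:mono} this applies everywhere in $\Omega$ with $c=-\frac12$. Hence $\Phi$ is a local diffeomorphism there, and \eqref{eqn:inv} follows.
\end{proof}

If $T$ is smooth on $\R^n$ and $DT\ge-\eps$, then integration along segments gives \eqref{eqn:mono} with $\eps$ in place of $\frac12$. For $c=-\eps$ and $0\le\eps\le\frac12$, the bound in \eqref{eqn:inv} is at most $1+2\eps$.

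\subsection{Construction of Walls}
\begin{lem}[Walls]\label{lem:wall}
Let $h:\R^n\to\R$ be smooth with bounded gradient, and let $\eps\in(0,1]$ and $\lambda>0$. There are a smooth function $H:\R^n\to[0,1]$ with bounded gradient and a smooth map $T:\R^n\to\R^n$ such that
\begin{enumerate}[a)]
\item $H=1$ where $h\ge1$, $\;H=0$ where $h\le-1$, and $T=0$ where $|h|\ge1$;
\item $|T|\le\eps$ and $DT\ge-\eps$ everywhere;
\item $DT\ge\lambda$ wherever $0<H<1$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a smooth $\beta:\R\to[0,1]$ which equals $1$ on $[-1,1]$ and is supported in $(-2,2)$. For $\omega\in(0,\frac14)$ put
\[
  b(t,s)=(\lambda+1)\,\beta\Big(\frac{t+\frac12\cos s}{\omega}\Big) \;,\qquad
  \bar b(t)=\frac1{2\pi}\int_0^{2\pi}b(t,s)\,ds \;.
\]
For fixed $t$, $b(t,s)$ vanishes unless $\cos s$ lies in a certain interval of length $8\omega$. As $\arccos$ is uniformly continuous, $\bar b\to0$ uniformly as $\omega\to0$. We fix $\omega$ so that $0\le\bar b\le\eps/2$. The function
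\[
  \Theta(t,s)=\int_0^s\big(b(t,\sigma)-\bar b(t)\big)\,d\sigma
\]
is smooth and $2\pi$-periodic in $s$. It vanishes for $|t|\ge1$, because then $|t+\frac12\cos s|\ge\frac12>2\omega$. In particular, $\Theta$ and $\partial_t\Theta$ are bounded.

Starting from $h_0=h$, we define successively for $i=1,\dots,n$
\[
  T_i(x)=\delta_i\,\Theta\Big(h_{i-1}(x),\frac{x_i}{\delta_i}\Big) \;,\qquad
  h_i(x)=\frac1\omega\Big(h_{i-1}(x)+\frac12\cos\frac{x_i}{\delta_i}\Big) \;,
\]
with $\delta_i>0$ to be chosen. Each $h_i$ has bounded gradient, and
\[
  \nabla T_i=\big((\lambda+1)\beta(h_i)-\bar b(h_{i-1})\big)\,e_i
  +\delta_i\,\partial_t\Theta\Big(h_{i-1},\frac{x_i}{\delta_i}\Big)\nabla h_{i-1} \;.
\]
The function $h_{i-1}$ does not depend on $\delta_i$. So we can take $\delta_i$ small enough that $|T_i|\le\eps/n$ and that the last term has norm at most $\eps/(2n)$. Then $T=(T_1,\dots,T_n)$ satisfies $|T|\le\eps$ and
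\begin{equation}\label{eqn:DT}
  DT=(\lambda+1)\diag\big(\beta(h_1),\dots,\beta(h_n)\big)+E \;,\qquad |E|\le\eps \;.
\end{equation}
This proves b).

Let $H=\vartheta\circ h_n$, where $\vartheta:\R\to[0,1]$ is smooth, equal to $0$ on $(-\infty,-1]$ and equal to $1$ on $[1,\infty)$. If $h_{i-1}(x)\ge1$, then $h_i(x)\ge1/(2\omega)>1$. Likewise $h_{i-1}(x)\le-1$ implies $h_i(x)<-1$. These two implications give a). They also show that $0<H(x)<1$ forces $|h_i(x)|<1$ for \emph{all} $i$. At such a point the diagonal matrix in \eqref{eqn:DT} is the identity, so $DT\ge\lambda+1-\eps\ge\lambda$.
\end{proof}

\subsection{Gluing on a Grid}
For a mesh size $\ell>0$ we consider the overlapping open cubes
\[
  Q_z=\ell\,\big(z+(-2,2)^n\big) \;,\qquad z\in\Z^n \;,
\]
which have diameter $4\sqrt n\,\ell$. It is essential below that $\eta$ does not depend on $\ell$.

\begin{prin}[Gluing Principle]\label{prin:glue}
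For all $n\ge1$ and $L,r>0$ there is an $\eta=\eta(n,L,r)\in(0,1]$ as follows. For every $\ell>0$ there are a smooth partition of unity $(\chi_z)$, with $\chi_z$ compactly supported in $Q_z$, and a diffeomorphism $\psi$ of $\R^n$ with $|\psi-\id|\le\ell$, which have this property.

Let $K\subset\R^{q\times n}$ be compact and stable, with $|A|\le L$ on $K$, and let $f:\R^n\to\R^q$ be $L$-Lipschitz. Let $g_z:Q_z\to\R^q$ be Lipschitz maps with
\[
  Dg_z\in K \quad\text{a.e.} \qquad\text{and}\qquad |g_z-f|\le\eta\ell \quad\text{on } Q_z \;.
\]
Then $G=\big(\sum_z\chi_zg_z\big)\circ\psi$ is Lipschitz, $DG\in K^r$ a.e., and $|G-f|\le(L+1)\ell$.
\end{prin}

\begin{proof}
Replacing each map $g$ by $\ell^{-1}g(\ell\,\cdot)$ reduces the statement to $\ell=1$. Put
\[
  \eps=\min\Big\{\frac12,\frac r{2L}\Big\} \;,\qquad \lambda=\frac{L+1}r \;.
\]
For $a=1,\dots,n$ we apply Lemma~\ref{lem:wall} to $h(x)=4x_a$, with parameters $\eps/n$ and $\lambda+1$, and call the result $H^a,T^a$. We set
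\[
  \chi_z(x)=\prod_{a=1}^n\Big(H^a(x-z_ae_a)-H^a\big(x-(z_a+1)e_a\big)\Big) \;,\qquad
  T(x)=\sum_{a=1}^n\sum_{j\in\Z}T^a(x-je_a) \;.
\]
The $a$-th factor of $\chi_z$ takes values in $[0,1]$, is supported in $z_a-\frac14\le x_a\le z_a+\frac54$, and sums to $1$ over $z_a\in\Z$. So $(\chi_z)$ is a partition of unity with the required supports, and $\sum_z|\nabla\chi_z|\le C_0$ for some $C_0=C_0(n,L,r)\ge1$. We take $\eta=1/C_0$.

For fixed $a$ the terms $T^a(\cdot-je_a)$ have disjoint supports. Hence $|T|\le\eps$ and $DT\ge-\eps$ everywhere, while $DT\ge\lambda$ on the set
\[
  W=\{x:\;0<H^a(x-je_a)<1\text{ for some }a\text{ and }j\} \;.
\]
Let $\Phi=\id+T$ and $\psi=\Phi^{-1}$, as in Lemma~\ref{lem:diffeo}.

Now let $u=\sum_z\chi_zg_z$. Since $\sum_z\nabla\chi_z=0$, we have almost everywhere
\[
  Du=\sum_z\chi_z\,Dg_z+\sum_z(g_z-f)\otimes\nabla\chi_z \;,\qquad\text{and so}\qquad |Du|\le L+1 \;.
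\]
Also $DG(\Phi(x))=Du(x)\,D\psi(\Phi(x))$ for a.e.\ $x$. There are two cases.
\begin{enumerate}[1.]
\item If $x\in W$, then $|DG(\Phi(x))|\le(L+1)/(1+\lambda)\le r$, and \eqref{eqn:rule2} gives $DG(\Phi(x))\in K^r$.
\item If $x\notin W$, then one $\chi_z(x)$ equals $1$ and the others equal $0$. These are extreme values, so all the gradients $\nabla\chi_z(x)$ vanish and $Du(x)=Dg_z(x)\in K$. As $|D\psi|\le1+2\eps$, rule \eqref{eqn:rule1} gives $DG(\Phi(x))\in K^{2L\eps}\subset K^r$.
\end{enumerate}
Since $\Phi$ preserves null sets, $DG\in K^r$ a.e. Finally, $|G-f|\le|u-f|\circ\psi+|f\circ\psi-f|\le1+L$.
\end{proof}

\section{Smoothing with a Constant Constraint}\label{sect:const}
By Rademacher's theorem, a Lipschitz map is nearly affine on most cubes of a fine grid. The Gluing Principle therefore smooths it outside a compact set of small volume. To deal with that set we stretch it strongly in \emph{one} direction, which may vary from point to point. Afterwards the map locally almost depends on only $n-1$ variables.

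\subsection{Stretching Sets of Small Volume}
We use the theorem of Caffarelli, Nirenberg and Spruck \cite{CNS} in the following form. If $B\subset\R^n$ is a ball and $\rho\in C^\infty(\overline B)$ is positive, then there is a convex $\phi\in C^\infty(\overline B)$ with $\det D^2\phi=\rho$ in $B$ and $\phi=0$ on $\partial B$. (For $n=1$ this is elementary.)

\begin{lem}[Small Sets]\label{lem:small}
For all $R,\lambda,\eps>0$ there is a $\mu>0$ as follows. If $Z\subset\overline B_R$ is compact and $\vol Z<\mu$, then there is a smooth $T:\R^n\to\R^n$ such that
\begin{enumerate}[a)]
\item $|T|\le\eps$ and $DT\ge-\eps$ everywhere;
\item at each point of $Z$, $DT$ is symmetric and positive semidefinite, and has an eigenvalue $\ge\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $B=B_{R+3}$. Choose a positive $\rho\in C^\infty(\overline B)$ with $\rho\ge\lambda^n$ on $Z$ and $\int_B\rho\le2\lambda^n\mu$. Let $\phi$ be as above, and let $d=-\min\phi$.

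We bound $d$ by Alexandrov's argument. If $|p|<d/(2R+6)$, then $\phi(x)-\langle p,x\rangle$ has an interior minimum, so $p\in\nabla\phi(B)$. Consequently,
\[
  \vol(B_1)\Big(\frac d{2R+6}\Big)^n\le\vol\big(\nabla\phi(B)\big)\le\int_B\det D^2\phi\le2\lambda^n\mu \;.
\]
We choose $\mu$ so small that this forces $2d\le\eps$.

Since $\phi$ is convex and $-d\le\phi\le0$, we have $|\nabla\phi|\le d$ on $B_{R+2}$. Let $\zeta:\R^n\to[0,1]$ be smooth, equal to $1$ on $B_{R+1}$ and compactly supported in $B_{R+2}$, with $|\nabla\zeta|\le2$. Put $T=\zeta\nabla\phi$. Then $|T|\le d$ and
\[
  DT=\zeta D^2\phi+\nabla\phi\otimes\nabla\zeta\ge-2d \;,
\]
which is a). On $Z$ we have $DT=D^2\phi$ and $\det D^2\phi\ge\lambda^n$, which gives b).
\end{proof}

\subsection{Induction on the Dimension}
\begin{theo}\label{theo:const}
Let $K\subset\R^{q\times n}$ be compact and stable, and let $f:\R^n\to\R^q$ be Lipschitz with $Df\in K$ a.e. Then for all $R,r,\delta>0$ there is a smooth $g:B_R\to\R^q$ with
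\[
  Dg\in K^r \qquad\text{and}\qquad |g-f|\le\delta \qquad\text{on } B_R \;.
\]
\end{theo}

\begin{proof}
We argue by induction on $n\ge1$. The induction hypothesis enters only through the following claim.

\medskip\noindent
\emph{Claim.} Let $K$ and $f$ be as in the theorem, let $a\in\R^n$, and let $S\in\R^{n\times n}$ be a singular contraction. On every bounded open set, and for every $r>0$, the map $x\mapsto f(a+Sx)$ is a uniform limit of smooth maps with derivative in $K^r$.

\medskip
If $n=1$, the map is constant and there is nothing to prove. Let $n\ge2$. Choose a linear isometry $J:\R^{n-1}\to\R^n$ whose range contains that of $S$, so that $S=JJ^TS$. The compact set $KJ=\{AJ:A\in K\}$ is stable, because $AJS'=(AJS'J^T)J$ for each contraction $S'$ of $\R^{n-1}$.

By Fubini's theorem there are points $a'$, arbitrarily close to $a$, such that $f$ is differentiable with $Df\in K$ at almost every point of the hyperplane $a'+J\R^{n-1}$. The map $y\mapsto f(a'+Jy)$ then has derivative in $KJ$ a.e. By the induction hypothesis it is, on any ball, a uniform limit of smooth maps $g'$ with $Dg'\in(KJ)^r$. The maps $x\mapsto g'(J^TSx)$ approximate $f(a'+Sx)$, and their derivatives lie in $(KJ)^rJ^TS\subset K^r$. Letting $a'\to a$ proves the claim.

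\medskip
We turn to the theorem, and may assume $r\le1$. Put
\[
  s=\frac r3 \;,\qquad L=1+\max_{A\in K}|A| \;,\qquad \eta=\eta(n,L,s) \;,
\]
\[
  \tau=\frac\eta{16\sqrt n\,L} \;,\qquad
  \eps=\min\Big\{\frac12,\frac s{2L},\frac\delta{3L}\Big\} \;.
\]
All matrices in $K^r$ have norm at most $L$. Let $\mu$ be given by Lemma~\ref{lem:small} for the parameters $R+2$, $1/\tau$ and $\eps$.

\medskip\noindent
\emph{First step: smoothing outside a small set.}
For a mesh size $\ell$, call the cube $Q_z$ \emph{good} if there is an affine map $g_z$ with derivative in $K$ and $|g_z-f|\le\eta\ell$ on $Q_z$. On the other cubes, which we call \emph{bad}, put $g_z=f$. Principle~\ref{prin:glue} yields a Lipschitz map $F$ with
\[
  DF\in K^s \quad\text{a.e.} \;,\qquad |F-f|\le(L+1)\ell \;.
\]
Consider the compact set
\[
  Z_\ell=\{x\in\overline B_{R+2}:\;\dist(x,Q_z)\le\ell\text{ for some bad cube }Q_z\} \;.
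\]
Since $|\psi-\id|\le\ell$, the map $F$ is smooth near every point of $\overline B_{R+2}\setminus Z_\ell$.

Suppose that $f$ is differentiable at $x$ and $Df(x)\in K$. Every cube within distance $\ell$ of $x$ lies in the closed ball of radius $(1+4\sqrt n)\ell$ about $x$. For small $\ell$ all these cubes are good, as the first order Taylor polynomial of $f$ at $x$ shows. Thus almost every point lies outside $Z_\ell$ for all small $\ell$, and $\vol Z_\ell\to0$ by dominated convergence. We fix $\ell$ so that $Z=Z_\ell$ has volume less than $\mu$ and $|F-f|\le\delta/3$.

\medskip\noindent
\emph{Second step: stretching the small set.}
Let $T$ be the map that Lemma~\ref{lem:small} provides for $Z$. Using Lemma~\ref{lem:diffeo}, put
\[
  \varphi=(\id+T)^{-1} \;,\qquad F_1=F\circ\varphi \;,\qquad Z_1=\varphi^{-1}(Z) \;.
\]
We have $|\varphi-\id|\le\eps$ and $|D\varphi|\le1+2\eps$. Hence $|F_1-F|\le\delta/3$, and $DF_1\in K^{2s}$ a.e.\ by \eqref{eqn:rule1}. The set $Z_1$ is compact, and $F_1$ is smooth on $B_{R+1}\setminus Z_1$.

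For $p\in Z_1$ the matrix $D\varphi(p)$ is symmetric, its eigenvalues lie in $(0,1]$, and one of them is at most $\tau$. Replacing that eigenvalue by zero gives a singular contraction $S_p$ with
\[
  |D\varphi(p)-S_p|\le\tau \;.
\]

\medskip\noindent
\emph{Third step: smoothing near the stretched set.}
We now use a new grid, of mesh size $\ell'$. We take $\ell'$ so small that $(1+4\sqrt n)\ell'\le1$, that $(L+1)\ell'\le\delta/3$, and that $|D\varphi(x)-D\varphi(p)|\le\tau$ whenever $p\in Z_1$ and $|x-p|\le4\sqrt n\,\ell'$.

If a cube $Q_z$ of the new grid contains a point $p\in Z_1$, then for all $x\in Q_z$
\[
  \big|F_1(x)-F\big(\varphi(p)+S_p(x-p)\big)\big|
  \le2L\tau|x-p|\le8\sqrt n\,L\tau\ell'=\tfrac12\eta\ell' \;.
\]
The claim, applied to $F$ and $K^s$, therefore gives a smooth map $g_z$ on $Q_z$ with $Dg_z\in K^{2s}$ and $|g_z-F_1|\le\eta\ell'$. On the cubes that miss $Z_1$ we put $g_z=F_1$.

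Principle~\ref{prin:glue}, applied to $F_1$ and $K^{2s}$, produces a map $G$ with $DG\in K^{3s}=K^r$ a.e.\ and $|G-F_1|\le\delta/3$. On $B_R$ only cubes contained in $B_{R+1}$ contribute to $G$, and on each of these $g_z$ is smooth. So $g=G|_{B_R}$ is smooth, and $|g-f|\le\delta$. As $K^r$ is closed, $Dg\in K^r$ everywhere.
\end{proof}

For a ball $B$ we write $tB$ for the concentric ball with $t$ times the radius.

\begin{cor}\label{cor:ball}
Let $K$ be compact and stable, and let $f$ be Lipschitz on a ball $B$ with $Df\in K$ a.e. For every $r>0$, the map $f$ is on $\frac34B$ a uniform limit of smooth maps with derivative in $K^r$.
\end{cor}

\begin{proof}
Let $\sigma:\R^n\to B$ be a radial diffeomorphism with $|D\sigma|\le1$ which is the identity on $\frac34B$. Then $D(f\circ\sigma)\in K$ a.e., and Theorem~\ref{theo:const} applies to $f\circ\sigma$.
\end{proof}

\section{Smoothing on Riemannian Manifolds}\label{sect:manifold}
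We can now state and prove the main result.

\begin{theo}[Smoothing Principle]\label{theo:main}
Let $M$ and $N$ be Riemannian manifolds, let $\Rel\subset J^1(M,N)$ be an open stable relation, and let $f$ be a Lipschitz solution of $\Rel$. For every continuous $\delta:M\to(0,\infty)$ there is a smooth solution $g$ of $\Rel$ with
\[
  \dist\big(g(x),f(x)\big)<\delta(x) \qquad\text{for all } x\in M \;.
\]
If $f$ is smooth near a closed set $C\subset M$, then $g$ can be chosen equal to $f$ near $C$.
\end{theo}

The relation $\Rel\cap\{(x,y,A):\dist(y,f(x))<\delta(x)\}$ is again open and stable, and $f$ is a Lipschitz solution of it. So we may omit the condition involving $\delta$ from the proof. We treat Euclidean domains first and then reduce the general case to them.

\subsection{Open Subsets of Euclidean Space}\label{subsect:open}
\begin{proof}[Proof of Theorem~\ref{theo:main} for $M=\Omega\subset\R^n$ open and $N=\R^q$]
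We first freeze the constraint. Every $x_0\in\Omega$ is the center of arbitrarily small balls $B$ for which there are a compact stable set $K$ and an $r>0$ such that $Df\in K$ a.e.\ in $B$ and
\begin{equation}\label{eqn:freeze}
  (x',y,A)\in\Rel \qquad\text{whenever}\qquad
  x\in B,\quad |x'-x|\le r,\quad |y-f(x)|\le r,\quad A\in K^r \;.
\end{equation}
To see this, take $\Cpt$ from Definition~\ref{def:rel} and put
\[
  K_0=\{AS:\;(x_0,f(x_0),A)\in\Cpt,\;|S|\le1\} \;.
\]
This set is nonempty, compact and stable, and $\{(x_0,f(x_0))\}\times K_0\subset\Rel$. As $\Rel$ is open, there is an $r>0$ such that $\Rel$ contains all $(x',y,A)$ with $|x'-x_0|\le2r$, $|y-f(x_0)|\le2r$ and $A\in K_0^{2r}$. Then $K=K_0^r$ works for all small $B$, by compactness of $\Cpt$ and continuity of $f$.

Let $\Sigma$ be the set of points near which $f$ is not smooth. It is closed in $\Omega$ and disjoint from $C$. We choose such balls $B^1,B^2,\dots$, with data $K_i,r_i$, so that the family is locally finite in $\Omega$, each closure lies in $\Omega\setminus C$, and the balls $\frac14B^i$ cover $\Sigma$. Write $j\sim i$ if $B^j\cap B^i\ne\emptyset$. For each $i$ there are finitely many such $j$. Let $L_i\ge1$ bound the norms of the matrices in $K_j^{r_j}$ for all $j\sim i$, and put
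\[
  \gamma_i=\min\Big\{\frac12,\frac{r_i}{4L_i}\Big\} \;,\qquad
  \eps_i=2^{-i}\min_{j\sim i}\gamma_j \;,\qquad
  \lambda_i=\frac{L_i+1}{r_i} \;.
\]

Next we construct the walls. Take smooth functions $h^i$ equal to $1$ on $\frac14B^i$ and to $-1$ outside $\frac12B^i$. Lemma~\ref{lem:wall}, with parameters $\eps_i$ and $\lambda_i$, gives $H^i$ and $T^i$. Both vanish outside $\frac12B^i$, and $H^i=1$ on $\frac14B^i$. Since $\sum_i\eps_i\le\frac12$, the sum $T=\sum_iT^i$ converges uniformly and satisfies the hypotheses of Lemma~\ref{lem:diffeo}. Let $\Phi=\id+T$ and $\psi=\Phi^{-1}$. By the choice of the constants,
\begin{align}
  |\Phi(x)-x|\le r_i \quad\text{and}\quad |D\psi(\Phi(x))|&\le1+2\gamma_i
     &&\text{if } x\in B^i \;, \label{eqn:psi1}\\
  |D\psi(\Phi(x))|&\le1/\lambda_i
     &&\text{if } 0<H^i(x)<1 \;. \label{eqn:psi2}
\end{align}
The functions
\[
  \chi_0=\prod_{j\ge1}(1-H^j) \;,\qquad \chi_i=H^i\prod_{1\le j<i}(1-H^j) \quad (i\ge1)
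\]
form a smooth partition of unity on $\Omega$, and $\chi_0$ vanishes near $\Sigma$.

Only now do we choose the local approximations. By Corollary~\ref{cor:ball} there are smooth maps $g_i$ on $\frac34B^i$ with $Dg_i\in K_i^{r_i/2}$ which are so close to $f$ that
\[
  |g_i-f|\le\min_{j\sim i}r_j \qquad\text{and}\qquad |g_i-f|\,|\nabla\chi_i|\le2^{-i} \;.
\]
The map $u=\chi_0f+\sum_{i\ge1}\chi_ig_i$ is smooth, with
\[
  Du=\chi_0Df+\sum_{i\ge1}\chi_iDg_i+\sum_{i\ge1}(g_i-f)\otimes\nabla\chi_i \;,
\]
where the first term is read as zero on $\Sigma$. On $B^i$ we have $|u-f|\le r_i$ and $|Du|\le L_i+1$.

We put $g=u\circ\psi$ and check for each $x\in\Omega$ that
\[
  j^1g(\Phi(x))=\big(\Phi(x),\,u(x),\,Du(x)\,D\psi(\Phi(x))\big)
\]
lies in $\Rel$.
\begin{enumerate}[1.]
\item Suppose $0<H^i(x)<1$ for some $i$. Then $x\in B^i$, and $|Dg(\Phi(x))|\le r_i$ by \eqref{eqn:psi2}. So $Dg(\Phi(x))\in K_i^{r_i}$, and \eqref{eqn:freeze} applies.
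\item Suppose $x$ lies in one of the balls and all $H^j(x)$ equal $0$ or $1$. Then one $\chi_j(x)$ equals $1$, the others vanish, and so do all $\nabla\chi_j(x)$. Thus either $Du(x)=Dg_i(x)$ with $x\in B^i$, or $x\notin\Sigma$ and $Du(x)=Df(x)$. In both cases $Du(x)\in K_i^{r_i/2}$ for some $i$ with $x\in B^i$. By \eqref{eqn:rule1} and \eqref{eqn:psi1}, $Dg(\Phi(x))\in K_i^{r_i}$, and \eqref{eqn:freeze} applies.
\item Suppose $x$ lies in none of the balls. Then $T=0$ and $u=f$ near $x$, so $g=f$ near $x$. Here $f$ is smooth, and $j^1f(x)\in\Rel$ by Definition~\ref{def:rel} and continuity.
\end{enumerate}
Hence $g$ is a smooth solution. The last case shows that $g=f$ near $C$.
\end{proof}

\subsection{Reduction of the General Case}
We extend $f$ to an open subset of Euclidean space. Stability is exactly the property that lets the constraint be extended with it.

\begin{proof}[Proof of Theorem~\ref{theo:main}]
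By Nash's theorem \cite{Nash56} we may regard $M\subset\R^n$ and $N\subset\R^q$ as isometrically embedded submanifolds. Let $\cp:\Omega_0\to M$ and $\pi:V\to N$ be the closest point projections of tubular neighborhoods. They are smooth submersions. At $x\in M$, the derivative $D\cp(x)$ is the orthogonal projector $P(x)$ onto $T_xM$, and likewise for $\pi$; see M\"arz and Macdonald \cite[Section~3]{MM} for this identity and for the calculus of the extension $f\circ\cp$.

Let $\widetilde\Rel$ be the set of all $(x,y,A)\in\Omega_0\times V\times\R^{q\times n}$ such that
\[
  \big(\cp(x),\,\pi(y),\,D\pi(y)AS\big)\in\Rel
  \qquad\text{for every contraction } S:T_{\cp(x)}M\to\R^n \;.
\]
This relation is stable. It is open, because $\Rel$ is open and the contractions form a bundle with compact fibers.

Put $\tilde f=f\circ\cp$. Preimages of null sets under a submersion are null, so
\[
  D\tilde f(x)=df(\cp(x))\,D\cp(x) \qquad\text{for a.e.\ } x\in\Omega_0 \;.
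\]
Fix $x_0\in M$ and take $\Cpt$ from Definition~\ref{def:rel}. For small $t\ge0$ the set
\[
  \widetilde\Cpt_t=\big\{\big(x,y,A\,D\cp(x)\big):\;|x-x_0|\le t,\;(\cp(x),y,A)\in\Cpt\big\}
\]
is compact, and it contains $j^1\tilde f(x)$ for a.e.\ $x$ with $|x-x_0|\le t$.

For $(x_0,y,A)\in\Cpt$ and $S$ as above, we have $D\pi(y)AP(x_0)S=A\,(P(x_0)S)$, and $P(x_0)S$ is a contraction of $T_{x_0}M$. Thus $\widetilde\Cpt_0\subset\widetilde\Rel$. The sets $\widetilde\Cpt_t$ decrease to $\widetilde\Cpt_0$ as $t\to0$, so $\widetilde\Cpt_t\subset\widetilde\Rel$ for some $t>0$. It follows that $\tilde f$ is a Lipschitz solution of $\widetilde\Rel$ on an open neighborhood $\Omega$ of $M$. It is smooth near the relatively closed set $\widetilde C=\Omega\cap\cp^{-1}(C)$.

Section~\ref{subsect:open} provides a smooth solution $\tilde g$ of $\widetilde\Rel$ on $\Omega$ which equals $\tilde f$ near $\widetilde C$. Put $g=\pi\circ\tilde g|_M$. Taking for $S$ the inclusion of $T_xM$ in $\R^n$, we see that $j^1g(x)\in\Rel$ for all $x\in M$. Moreover, $g=f$ near $C$.
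\end{proof}

\section{The $k$-Dilation of Lipschitz Maps}\label{sect:dil}
Since $|\Lambda^k(AS)|\le|\Lambda^kA|$ for every contraction $S$, upper bounds on dilations are stable.

\begin{theo}[Smoothing with Dilation Bounds]\label{theo:dil}
Let $f:M\to N$ be a locally Lipschitz map between Riemannian manifolds. There are smooth maps $g_j:M\to N$ which converge uniformly to $f$ and satisfy
\[
  \lim_{j\to\infty}\Dil_k(g_j)=\Dil_k(f) \qquad\text{for all } k=1,\dots,\dim M \;.
\]
Moreover, every sequence of smooth maps $g_j$ that converges locally uniformly to $f$ satisfies
\begin{equation}\label{eqn:lsc}
  \Dil_k(f)\le\liminf_{j\to\infty}\Dil_k(g_j) \;.
\end{equation}
\end{theo}

\begin{proof}
We begin with \eqref{eqn:lsc}, which is the classical lower semicontinuity of area. Let $f$ be differentiable at $x$, let $A=df(x)$, and suppose that $c=|\Lambda^kA|>0$. Given $\eps\in(0,1)$, we work in normal coordinates about $x$ and $f(x)$ that are $(1+\eps)$-bi-Lipschitz.

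There is a $k$-plane $E$ such that $A|_E:E\to AE$ has Jacobian $c$. Let $\Pi$ be the orthogonal projector onto $AE$, and let $D\subset E$ be the closed disc of radius $t$ about the origin. If $t$ is small and then $j$ is large, the map $(A|_E)^{-1}\Pi\,g_j$ differs from the identity by at most $\eps t$ on $D$. By Brouwer's theorem its image contains $(1-\eps)D$. The area formula gives
\[
  (1-\eps)^k\,c\le(1+\eps)^{2k}\Dil_k(g_j) \;,
\]
and \eqref{eqn:lsc} follows.

For the first assertion, consider the relation
\[
  \Rel_j=\big\{(x,y,A):\;|\Lambda^kA|<\Dil_k(f)+1/j\text{ for }k=1,\dots,\dim M\big\} \;,
\]
where a condition with $\Dil_k(f)=\infty$ is void. It is open and stable, and $f$ is a Lipschitz solution of it. Theorem~\ref{theo:main} gives a smooth solution $g_j$ within distance $1/j$ of $f$. Then $\Dil_k(g_j)\le\Dil_k(f)+1/j$, and \eqref{eqn:lsc} completes the proof.
\end{proof}

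\paragraph{Remark}
There are two natural ways to extend the $k$-dilation beyond smooth maps. One uses the almost everywhere defined derivative. The other takes the infimum of $\liminf\Dil_k(g_j)$ over all smooth uniform approximations, and makes sense for every continuous map. Theorem~\ref{theo:dil} says that the two agree on Lipschitz maps. Theorem~\ref{theo:main} applies equally to upper bounds on individual singular values, or on the comass of $f^*\alpha$ for a continuous form $\alpha$ on $N$. These bounds may depend continuously on the point.

\subsection{Homotopy Classes}
\begin{cor}\label{cor:homotopy}
Let $M$ and $N$ be closed Riemannian manifolds, let $\mathcal H$ be a homotopy class of maps $M\to N$, and let $1\le k\le\dim M$.
\begin{enumerate}[1.]
\item The infimum of $\Dil_k$ over the Lipschitz maps in $\mathcal H$ equals its infimum over the smooth maps in $\mathcal H$.
\item The class $\mathcal H$ contains a Lipschitz map with $\rank df<k$ a.e.\ if and only if it contains smooth maps $g_j$ with $\sup_j\Dil_1(g_j)<\infty$ and $\Dil_k(g_j)\to0$.
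\end{enumerate}
\end{cor}

\begin{proof}
Uniformly close maps into $N$ are homotopic. So Theorem~\ref{theo:dil} gives part 1 and the ``only if'' of part 2. Conversely, by the Arzel\`a--Ascoli theorem a subsequence of $(g_j)$ converges uniformly to a Lipschitz map $f\in\mathcal H$, and $\Dil_k(f)=0$ by \eqref{eqn:lsc}.
\end{proof}

By part 1, any lower bound for the $k$-dilation of the smooth maps in a homotopy class holds for the Lipschitz maps, with the same constant. We record two cases, for unit spheres.

Guth \cite[Main Theorem]{Guth} proves that for $m\ge3$ there is a $c(m)>0$ such that every homotopically nontrivial $C^1$ map $\Sph^m\to\Sph^{m-1}$ has $\Dil_k\ge c(m)$ for $k\le(m+1)/2$. Tsui and Wang \cite{TW} prove that for $m,m'\ge2$ every smooth map $\Sph^m\to\Sph^{m'}$ with $\Dil_2<1$ is null-homotopic. Corollary~\ref{cor:homotopy} turns these results into the following.

\begin{cor}\label{cor:spheres}
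\leavevmode
\begin{enumerate}[1.]
\item If $m\ge3$ and $f:\Sph^m\to\Sph^{m-1}$ is Lipschitz and homotopically nontrivial, then $\Dil_k(f)\ge c(m)$ for all $k\le(m+1)/2$. In particular, $\rank df\ge\lfloor(m+1)/2\rfloor$ on a set of positive measure.
\item If $m,m'\ge2$, then every Lipschitz map $f:\Sph^m\to\Sph^{m'}$ with $\Dil_2(f)<1$ is null-homotopic.
\end{enumerate}
\end{cor}

For $m=3,4$ the statement about the rank is contained in \cite{GHP}, where rank $m-1$ is obtained in both cases.

\subsection{Example 1}
The relation in Theorem~\ref{theo:main} has to be open, that is, a small loss cannot be avoided. Building on \cite{WY}, Goldstein, Haj{\l}asz and Pankka \cite{GHP} construct a homotopically nontrivial $C^1$ map $f:\Sph^5\to\Sph^4$ with $\rank df\le3$ everywhere. It solves the closed stable relation $\{\Lambda^4A=0\}$. A smooth map close to $f$ is homotopically nontrivial, hence surjective. By Sard's theorem it has rank $4$ somewhere.

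\subsection{Example 2}
Stability cannot be dropped either. The function $f(x)=|x|$ on $\R$ is a Lipschitz solution of the open relation $\{A\ne0\}$. Every smooth solution is monotone, so none is uniformly close to $f$ on $[-1,1]$.

\section{Conclusions}
For open constraints that survive precomposition with contractions, Lipschitz solutions are uniform limits of smooth ones (Theorem~\ref{theo:main}), with no convexity assumption. The role of convexity is taken over by two changes of variables. One stretches a separating wall in all directions (Lemma~\ref{lem:wall}), and the other stretches a set of small volume in one direction (Lemma~\ref{lem:small}).

For the $k$-dilation this rules out any gap between smooth and Lipschitz maps, both near a given map (Theorem~\ref{theo:dil}) and within a homotopy class (Corollary~\ref{cor:homotopy}). The local Lipschitz bound is used in an essential way, since it determines how strongly the walls must be stretched. We therefore make no claim about continuous or Sobolev maps of bounded $k$-dilation. Nor do we address Guth's further question \cite[Section~13]{Guth} whether the infimal dilation is attained in some weaker class of maps.

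\end{document}
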